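\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\F{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\EE{\mathcal{E}}
\def\one{\mathbf{1}}
\def\ee{\epsilon}
\def\supp{\operatorname{supp}}
\def\diag{\operatorname{diag}}

\begin{document}

\begin{center}
{\large\bf THE STRONG LAW FOR VERTEX-REINFORCED RANDOM WALK}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf ABSTRACT:} A vertex-reinforced random walk on $\{1,\dots,d\}$ steps from $i$ to $j$ with probability proportional to $R_{ij}$ times the number of visits already paid to $j$, where $R$ is a symmetric nonnegative matrix. It is proved that the fractional occupation vector converges almost surely for every such $R$, as Pemantle conjectured in 1992. The limit is almost surely a stable equilibrium of the replicator equation, and it determines the growth exponent of the number of visits to each state. It follows that a conjecture of Bena\"{\i}m and Tarr\`es, on walks that localize in an infinite graph, is also true.

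\section{Introduction}

Let $R$ be a symmetric $d\times d$ matrix with nonnegative entries and no zero row. Fix a state $Y_0\in\{1,\dots,d\}$ and positive weights $S_1(0),\dots,S_d(0)$. Vertex-reinforced random walk is the process given by
$$\P(Y_{n+1}=j\mid Y_0,\dots,Y_n)=\frac{R_{Y_n,j}S_j(n)}{\sum_kR_{Y_n,k}S_k(n)},\qquad S_j(n+1)=S_j(n)+\one_{\{Y_{n+1}=j\}}.$$
Its occupation vector $V(n)=S(n)/\sum_jS_j(n)$ lies in the unit simplex $\triangle$. The subject of this paper is the limit of $V(n)$. Call $i$ and $j$ adjacent if $R_{ij}>0$, so that the states form a graph, possibly with loops. Write $\Gamma(A)$ for the set of states adjacent to some member of $A$.

Pemantle \cite{Pe2} showed that $V(n)$ approaches the union of two sets: the critical points of the quadratic form of $R$ on the faces of $\triangle$, and the points at which the walk with frozen weights is reducible. He deduced convergence when the off-diagonal entries of $R$ are positive and all its principal submatrices are invertible. His Conjecture 1 is that neither hypothesis is needed. Symmetry is needed, by a counterexample of Bena\"{\i}m \cite{Be}.

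Later results on graphs that are not complete are of two kinds. Almost sure behavior has been found on particular graphs, notably $\mathbb Z$ \cite{PV,Ta1} and complete graphs with leaves attached \cite{LV,QT}. On general graphs, Volkov \cite{Vo} and Bena\"{\i}m and Tarr\`es \cite{BT} identified patterns on which the walk localizes with positive probability. The closest work to the present one is \cite{BT}, where it is conjectured that a walk which localizes always converges to a stable equilibrium.

\begin{defn}
For $v\in\mathbb R^d$ let $N_i(v)=\sum_jR_{ij}v_j$ and $H(v)=\sum_iv_iN_i(v)$. A point $p\in\triangle$ is a \emph{Nash point} if $N_i(p)\le H(p)$ for all $i$. For such a point let $J(p)=\{i:N_i(p)=H(p)\}$.
\end{defn}

A Nash point has $H(p)>0$ and $\supp p\subseteq J(p)\subseteq\Gamma(\supp p)$. In particular it is a critical point in the sense of \cite{Pe2}.

\begin{defn}
A Nash point $p$ is \emph{stable} if $H(u)\le0$ for every $u\in\mathbb R^d$ that vanishes off $\supp p$ and has $\sum_iu_i=0$. It is \emph{strictly stable} if in addition $J(p)=\supp p$.
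\end{defn}

Stability says that the linearization at $p$ of the replicator equation
\begin{equation}\label{rep}
\dot v_i=v_i\,(N_i(v)-H(v))
\end{equation}
on $\triangle$ has no positive eigenvalue, so these are the notions used in \cite{BT}. The following theorems assume nothing further about $R$. The first and third are proved in Sections \ref{conv} and \ref{onecl}, and the second in Section \ref{stab}.

\begin{thm}\label{T1}
With probability one, $V(n)$ converges to a Nash point $V(\infty)$.
\end{thm}

\begin{thm}\label{T2}
With probability one, $V(\infty)$ is stable.
\end{thm}

\begin{thm}\label{T3}
Let $p=V(\infty)$ and let $\mathcal R$ be the set of states visited infinitely often. With probability one,
$$\lim_{n\to\infty}\frac{\log S_i(n)}{\log n}=\frac{N_i(p)}{H(p)}\ \text{ for all }i,\qquad \Gamma(\supp p)\subseteq\mathcal R\subseteq\Gamma(J(p)).$$
\end{thm}

Together these give the conjecture of \cite[Section 1]{BT}.

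\begin{cor}\label{C4}
Consider the walk on a locally finite graph with symmetric weights $R$. Almost surely on the event that it visits only finitely many vertices, its empirical occupation measure converges to a stable point $p$, and $\mathcal R$ lies within distance two of $\supp p$. If $p$ is strictly stable then $\mathcal R=\Gamma(\supp p)$.
\end{cor}

Here is why the theorems should be true. If the walk mixes quickly, then $V(n)$ follows (\ref{rep}) on a logarithmic time scale, with errors small enough that the deterministic convergence proof of Akin, Hofbauer and Losert \cite{AH,LA} can be carried through. The obstacle, pointed out in \cite{BT}, is that the walk may divide its time among heavy clusters joined by seldom visited states, and then it need not follow (\ref{rep}) at all. But such clusters evolve almost deterministically, each on its own clock. For two of them to keep pace forever, the noise in the passages between them must add up to a value fixed in advance. This has probability zero, much as two explosion times almost surely differ in Rubin's construction \cite{Da}.

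Examples and remaining questions are in Section \ref{ex}.

\section{Preliminaries}

The walk never leaves the component of $Y_0$, so assume that the graph is connected. Put $\rho=\max R_{ij}$, and write $x_A=\sum_{i\in A}x_i$ for a vector $x$ and a set $A$.

The proofs use the continuous-time walk of Qin and Tarr\`es \cite{QT}, which builds on \cite{Da,Ta2,ST}. Let $W_1,\dots,W_d$ be independent, with $W_j$ Gamma distributed with shape $S_j(0)$ and scale one. Given $W$, start a process $X$ at $Y_0$, let $T_i(t)$ be the time it spends at $i$ before $t$, and put
\begin{equation}\label{z}
z_j(t)=W_j\exp N_j(T(t)).
\end{equation}
The process jumps from $i$ to $j$ at rate $R_{ij}z_j(t)$. A jump from a state to itself counts as a jump. Let $Z_j(t)$ be $S_j(0)$ plus the number of jumps to $j$ up to time $t$.

\begin{lem}
Averaged over $W$, the sequence of states visited by $X$ has the law of $Y$.
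\end{lem}

\begin{proof}
The integrated rate of jumps to $j$ is $z_j(t)-W_j$. So the likelihood of a path on $[0,t]$ depends on $W$ only through $\prod_jW_j^{Z_j(t)-S_j(0)}e^{-(z_j(t)-W_j)}$. Given the path, $z_j(t)$ is therefore Gamma with shape $Z_j(t)$ and scale one. In its own filtration, $X$ thus jumps from $i$ to $j$ at rate $R_{ij}Z_j(t)$.
\end{proof}

From now on $W$ is fixed and $\F_t$ is the filtration of $X$. For a stopping time $\sigma$, write $\P_\sigma$ and $\E_\sigma$ for conditioning on $\F_\sigma$. Set
$$\nu=\sum_iz_i,\qquad v=z/\nu,\qquad q(t)=T(t)/t,\qquad \xi(t)=T(t)-\int_0^tv(s)\,ds.$$
By (\ref{z}), $0\le\dot z_j/z_j\le\rho$, and $\log\nu(t)$ lies between two positive multiples of $t$ for large $t$.

The counting process $Z_j$ has compensator $z_j-W_j$. So almost surely either both are bounded, or both tend to infinity and $Z_j/z_j\to1$. This has three consequences. First, it is enough to study $v(t)$ in place of $V(n)$. Second, for every large $t$ there is a $t'\le t$ with
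\begin{equation}\label{last}
z_{X_{t'}}(t')\ge\nu(t)/2d,
\end{equation}
namely the time of the last jump to the state that is heaviest at time $t$. Third, since every jump to $i$ comes from a neighbor, $N_i(z)/z_i$ is bounded away from zero. It therefore suffices to fix $c_0>0$ and prove the theorems on the event
$$\Omega_0=\{N_i(z(t))\ge c_0z_i(t)\text{ for all }i\text{ and }t\}.$$
The letters $c,C$ denote positive nonrandom constants, which may depend on $R,W,c_0$ and on a Nash point under discussion. The threshold in the phrase ``for all large $t$'' may be random.

Freezing $z$ gives a reversible Markov chain with generator
$$\LL g(i)=\sum_jR_{ij}z_j\,(g(j)-g(i))$$
and conductances $c_{ij}=R_{ij}z_iz_j$. Let $r_{ab}$ be the effective resistance between $a$ and $b$. It is a metric, and it is nonincreasing in time. For $a\ne b$ let $g_{ab}(i)$ be $r_{ab}$ times the probability that the frozen chain started at $i$ hits $a$ before $b$. Then
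$$0\le g_{ab}\le r_{ab}=g_{ab}(a),\qquad g_{ab}(b)=0,\qquad -\LL g_{ab}=\one_a/z_a-\one_b/z_b.$$
By the matrix-tree theorem, resistances and hitting probabilities are ratios of polynomials in $z$ with nonnegative coefficients and degree at most $2d$. This remains true if the chain is killed at a constant rate. Hence each such quantity $F$, and each $F=g_{ab}(i)$, satisfies
\begin{equation}\label{lip}
|\dot F|\le C_1F,\qquad C_1=4d\rho.
\end{equation}

Let $g_t$ be an adapted function on the states, locally Lipschitz in $t$, with sup norm $\|g_t\|\le1/2$. Put $f_t=-\LL g_t$. Then
$$\MM_t[g]=\frac{1+g_t(X_t)}{1+g_\sigma(X_\sigma)}\exp\int_\sigma^t\frac{f_s-\dot g_s}{1+g_s}(X_s)\,ds,\qquad t\ge\sigma,$$
is a positive local martingale. With integrals taken over $[\sigma,t]$ along the path of $X$,
\begin{equation}\label{expand}
\log\MM_t[g]=\int f-\int fg+O\Big(\sup\|g\|\,\big(1+\textstyle\int|fg|\big)+\int\|\dot g\|\Big),
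\end{equation}
where the implied constant is absolute.

The first use of $\MM$ is an upper bound on the noise. For $a,b\in A$ let
$$\xi^A_{ab}(t)=\int_0^t\frac{z_b\,dT_a-z_a\,dT_b}{z_A}.$$
The superscript is omitted when $A$ contains all states, so that $\xi_a=\sum_b\xi_{ab}$.

\begin{lem}\label{avg}
Suppose $\kappa>0$ is $\F_\sigma$-measurable and $z_az_br_{ab}/z_A\le\kappa$ at time $\sigma$. Then for $y\ge1$,
$$\P_\sigma\Big(\sup_{0\le s\le1}|\xi^A_{ab}(\sigma+s)-\xi^A_{ab}(\sigma)|>y\sqrt\kappa\Big)\le Ce^{-cy},$$
with constants depending only on $R$. Consequently, almost surely for all large $t$,
\begin{equation}\label{avgas}
\sup_{0\le s\le1}|\xi^A_{ab}(t+s)-\xi^A_{ab}(t)|\le t\sqrt{\nu(t)r_{ab}(t)}.
\end{equation}
\end{lem}

\begin{proof}
The claim is trivial if $\kappa>1$ or $a=b$. Otherwise take $g=\pm c\kappa^{-1/2}(z_az_b/z_A)g_{ab}$, with $c$ small enough that $\|g\|\le1/2$ on $[\sigma,\sigma+1]$. This is possible by (\ref{lip}). On that interval $\dot g$ and $fg$ are bounded, so
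$$\log\MM_t[g]=\pm c\kappa^{-1/2}\big(\xi^A_{ab}(t)-\xi^A_{ab}(\sigma)\big)+O(1).$$
Now apply the maximal inequality. For (\ref{avgas}), use Borel--Cantelli at integer times $k$ with $y=\sqrt k$.
\end{proof}

The second use is to show that the noise cannot be confined near a prescribed value.

\begin{lem}\label{anti}
For each $M\ge1$ there is a $c_*>0$ with the following property. Let $\sigma\le\sigma'\le\infty$ be stopping times with $\sigma$ finite. Let $g$ be adapted and locally Lipschitz, let $f=-\LL g$, and let $y$ be $\F_\sigma$-measurable. With integrals and suprema over $[\sigma,\sigma')$, the $\P_\sigma$-probability that all of the following hold is at most $1-c_*$:
\begin{enumerate}
\item[(i)] $\sup\|g\|+\int\|\dot g\|\le c_*$;
\item[(ii)] $\int|fg|\le M$ and $\int fg\ge1/M$;
\item[(iii)] $|\int f-y|\le c_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G$ be the event in question. Stop the process when (i) or the first half of (ii) is about to fail; this changes nothing on $G$. Choose $u=\pm1$ with $uy\le0$. If $c_*$ is small, (\ref{expand}) gives $\MM_t[ug]^2\le e^{2M+1}\MM_t[2ug]$. So $\MM[ug]$ is an $L^2$-bounded martingale, and its terminal value has mean one and second moment at most $e^{2M+1}$. On $G$ that value is at most $e^{-1/(2M)}$, again by (\ref{expand}). By Cauchy--Schwarz,
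$$1\le e^{-1/(2M)}+\big(e^{2M+1}\P_\sigma(G^c)\big)^{1/2},$$
which bounds $\P_\sigma(G^c)$ below in terms of $M$.
\end{proof}

Bounds of this kind become almost sure statements through the next lemma.

\begin{lem}\label{levy}
Let $\sigma_k\ge k$ be nondecreasing stopping times, and let $G_k$ be events with $\P_{\sigma_k}(G_k)\le1-c$ on $\{\sigma_k<\infty\}$. Then the probability is zero that every $\sigma_k$ is finite and $G_k$ occurs for all large $k$.
\end{lem}

\begin{proof}
Let $E$ be the event that every $\sigma_k$ is finite and $G_k$ occurs for all $k\ge k_0$. Then $\P_{\sigma_k}(E)\le1-c$ for $k\ge k_0$, while $\P_{\sigma_k}(E)\to\one_E$ by L\'evy's zero-one law.
\end{proof}

The last lemma says that the walk is unlikely ever to linger at states much lighter than the one it occupies now. It needs no assumption on mixing.

\begin{lem}\label{descent}
Let $0<\ee<1$ and $y=z_{X_\sigma}(\sigma)$. The $\P_\sigma$-probability that $\Omega_0$ occurs and the set $\{t\ge\sigma:z_{X_t}(t)\le\ee^dy\}$ has measure greater than $\sqrt\ee$ is at most $C\sqrt\ee$.
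\end{lem}

\begin{proof}
Let $\zeta$ be the first time after $\sigma$ at which $N_i(z)<c_0z_i$ for some $i$. The drift of $1/z_a+\one_a(X)/z_a^2$ is zero when $X\ne a$ and at most $-N_a(z)/z_a^2$ when $X=a$. Hence for any stopping time $\sigma'$ between $\sigma$ and $\zeta$,
\begin{equation}\label{clock}
\E_{\sigma'}\int_{\sigma'}^\zeta\frac{dT_a}{z_a}\le\frac C{z_a(\sigma')}.
\end{equation}

Grow a set $A=A(t)$ as follows. Begin with $\{X_\sigma\}$. Whenever a state outside $A$ has weight at least $\ee^{|A|}y$, add it to $A$, one state at a time. Members of $A$ have weight at least $\ee^{|A|-1}y>\ee^dy$, while $U=A^c$ has $z_U\le d\ee^{|A|}y$. So it suffices to bound the time spent in $U$.

Let $\Lambda=C_1+2$. Let $\psi(i)$ be the probability that the frozen chain, started at $i$ and killed at rate $\Lambda$, dies before reaching $A$. Then $\psi=0$ on $A$ and $\LL\psi=-\Lambda(1-\psi)$ on $U$. By (\ref{lip}), $\dot\psi+\LL\psi\le-1$ at any state of $U$ where $\psi\le1/2$. Since $\sum_iz_i\LL\psi(i)=0$ and $\LL\psi\ge0$ on $A$, each $a\in A$ has $\LL\psi(a)\le\Lambda z_U/z_a$. When $A$ grows, $\psi$ decreases. Stopping at the earlier of $\zeta$ and the first time that $\psi(X)>1/2$ therefore gives
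$$\E_\sigma\big[\psi(X)+\text{time spent in }U\big]\le\Lambda\,\E_\sigma\int_\sigma^\zeta z_U\sum_{a\in A}\frac{dT_a}{z_a}\le C\ee.$$
The last step applies (\ref{clock}) at each of the at most $d$ times when $A$ is created or enlarged. Markov's inequality now bounds the probability that $\psi(X)$ exceeds $1/2$ before $\zeta$ by $C\ee$. It bounds the probability that more than $\sqrt\ee$ time is spent in $U$ before stopping by $C\sqrt\ee$.
\end{proof}

\begin{cor}\label{light}
Almost surely on $\Omega_0$, for all large $t$ and all $u\ge\sqrt t$, the set $\{s\in[t,t+1]:v_{X_s}(s)\le e^{-u}\}$ has measure at most $e^{-u/4d}$.
\end{cor}

\begin{proof}
Let $\sigma_k$ be the first time that $z_X\ge e^k$. By the lemma and Borel--Cantelli, for all large $k$ and all integers $l\ge k^{1/3}$, the time spent after $\sigma_k$ with $z_X\le e^{k-l}$ is at most $e^{-l/2d}$. Take $k=\lfloor\log(\nu(t)/2d)\rfloor$, so that $\sigma_k\le t$ by (\ref{last}), and take $l=\lfloor u-C\rfloor$.
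\end{proof}

\section{Proofs of convergence results}\label{conv}

The first step concerns the time averages $q(t)$. Its proof is modeled on the convergence of fictitious play in games with identical interests \cite{MS}.

\begin{pr}\label{nash}
Almost surely on $\Omega_0$ there is an $h_\infty>0$ such that $t^{-1}\log\nu(t)\to h_\infty$ and every limit point of $q(t)$ is a Nash point at which $H=h_\infty$.
\end{pr}

\begin{proof}
By (\ref{z}),
\begin{equation}\label{trop}
\log z_i(t)=tN_i(q(t))+O(1),\qquad\log\nu(t)=t\max_iN_i(q(t))+O(1).
\end{equation}
Let $G(q)=\max_iN_i(q)-H(q)\ge0$. Then
$$\frac d{dt}H(q)=\frac2t\big(N_{X_t}(q)-H(q)\big)=\frac{2G(q)}t+O\Big(\frac{1+|\log v_{X_t}(t)|}{t^2}\Big).$$
The error is integrable, by Corollary \ref{light} with $u=\sqrt t$ and the bound $|\log v_i|=O(t)$. Since $H$ is bounded, $H(q(t))$ converges and $\int^\infty G(q(t))\,dt/t<\infty$. As $G(q(t))$ is a Lipschitz function of $\log t$, it tends to zero. The assertions now follow from (\ref{trop}).
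\end{proof}

\begin{defn}
Let $p$ be a Nash point. An edge $ij$ is \emph{strong} if $N_i(p)+N_j(p)>H(p)$. Two members of $J(p)$ are in the same \emph{class} if they are joined by a path of strong edges, which may leave $J(p)$.
\end{defn}

Every edge within $J(p)$ is strong, so different classes are not adjacent. Every member of $J(p)$ has a neighbor in $\supp p$, so every class meets $\supp p$. Within a class the walk mixes quickly, in the following sense.

\begin{lem}\label{local}
Each Nash point $p$ has a neighborhood $O$ and a constant $\beta>0$ such that, almost surely on $\Omega_0$, for all large $t$ with $q(t)\in O$:
\begin{enumerate}
\item[(i)] $v_i(t)\le e^{-\beta t}$ for $i\notin J(p)$, and $\nu(t)r_{ab}(t)\le e^{-\beta t}$ for $a,b$ in the same class;
\item[(ii)] the time spent outside $J(p)$ during $[t,t+1]$ is at most $e^{-\beta t}$;
\item[(iii)] for $a$ in a class $A$ and $0\le s\le1$,
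$$\Big|T_a(t+s)-T_a(t)-\int_t^{t+s}\frac{z_a}{z_A}\,dT_A\Big|\le e^{-\beta t}.$$
\end{enumerate}
The exceptional null set does not depend on $p$.
\end{lem}

\begin{proof}
Part (i) follows from (\ref{trop}), since $r_{ab}$ is at most the sum of $1/c_{ij}$ along a path of strong edges. After decreasing $\beta$, part (ii) follows from Corollary \ref{light}, and part (iii) from (\ref{avgas}) summed over $b\in A$.
\end{proof}

The main step is the next proposition, which is proved in Section \ref{onecl}.

\begin{pr}\label{one}
Almost surely on $\Omega_0$, every limit point of $q(t)$ has exactly one class.
\end{pr}

\begin{proof}[Proof of Theorem \ref{T1}]
Cover the limit set of $q(t)$ by finitely many of the neighborhoods in Lemma \ref{local}, each belonging to a point with one class. By parts (i)--(iii), the oscillation of $\xi$ on $[t,t+1]$ is exponentially small. So for some random $\beta>0$,
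\begin{equation}\label{xi}
\xi(t)=\xi(\infty)+O(e^{-\beta t}).
\end{equation}
Put $\bar z_i=z_i\exp N_i(\xi(\infty)-\xi(t))$ and $\bar v=\bar z/\sum_i\bar z_i$. Then $\bar v-v=O(e^{-\beta t})$ and
\begin{equation}\label{zbar}
\frac d{dt}\log\bar z_i=N_i(v),\qquad\frac d{dt}\log\bar v_i=N_i(\bar v)-H(\bar v)+O(e^{-\beta t}).
\end{equation}

The rest is the entropy argument of \cite{AH,LA}, with an error term. Let $\Phi(v)=\sum_iv_i(N_i(v)-H(v))^2$. By (\ref{zbar}), $\frac d{dt}H(\bar v)=2\Phi(\bar v)+O(e^{-\beta t})$. Hence $\int^\infty\Phi(\bar v)\,dt<\infty$ and $H(\bar v)$ converges. If $p$ is any limit point of $\bar v$, it also follows that $H(\bar v(t))\le H(p)+O(e^{-\beta t})$.

Let $I(t)=\sum_ip_i\log(p_i/\bar v_i(t))$. By the symmetry of $R$,
$$\dot I=H(\bar v)-H(p)+\sum_j\bar v_j\big(H(p)-N_j(p)\big)+O(e^{-\beta t}).$$
If $N_j(p)\ne H(p)$, then $\bar v_j=O(\Phi(\bar v))$ while $\bar v$ is near $p$. So whenever $I$ is below a suitable positive level, $\dot I$ is at most an integrable function of $t$. Since $\liminf I=0$, this forces $I\to0$, that is, $v(t)\to p$. Finally $q(t)\to p$ by (\ref{xi}), so $p$ is a Nash point.
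\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The exponents are given by (\ref{trop}), since $q(t)\to p$ and $Z_i/z_i$ is bounded above and below. A state $k$ is visited infinitely often if and only if $z_k\to\infty$, that is, if and only if $T_j(\infty)=\infty$ for some neighbor $j$ of $k$. This holds for each $j\in\supp p$, and by Lemma \ref{local}(ii) it fails for each $j\notin J(p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}, given Theorem \ref{T2}]
Let $F$ be a finite connected set containing $Y_0$. Until it leaves $F$, the walk may be coupled to agree with the walk on the finite graph $F\cup\Gamma(F)$. Apply the three theorems to that graph, and take the union over the countably many choices of $F$.
\end{proof}

\section{Proof of Proposition \ref{one}}\label{onecl}

Fix a Nash point $p$ with at least two classes, and write $J=J(p)$. By Proposition \ref{nash} and Lindel\"of's theorem, it suffices to find an $\eta>0$ such that $|q(t)-p|>\eta$ for all large $t$. Throughout this section, assertions about large $t$ are meant almost surely on $\Omega_0$.

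Take $\beta$ from Lemma \ref{local}. Let $O_k$ be the closed ball of radius $\delta_0/k$ about $p$, and say that a time $t$ is \emph{in} $O_k$ if $q(t)\in O_k$. Choose $\delta_0$ so small that at large times in $O_1$ the lemma applies, $q_b\ge p_b/2$ for all $b$, and $z_A\ge e^{-\beta t/2}\nu$ for each class $A$. Let $\delta\le\delta_0/100$ be a small constant, to be fixed in the next proof. For $k\le5$, if $t$ is in $O_{k+1}$ then all of $[t-\delta t,t+\delta t]$ is in $O_k$.

Begin by showing that each class evolves deterministically on its own clock. Given a time $t$ and a class $A$, let $\tau_A(s)=T_A(t+s)-T_A(t)$. For $\theta\in\mathbb R^A$, extended by zero, put
$$m(\theta)=\sum_{a\in A}z_a(t)e^{N_a(\theta)},\qquad P_a(\theta)=z_a(t)e^{N_a(\theta)}/m(\theta)\quad(a\in A).$$
Let $\hat\theta$ solve $\hat\theta'=P(\hat\theta)$ with $\hat\theta(0)=0$, and define $\phi_A(\tau)=\log m(\hat\theta(\tau))$. This function is $\F_t$-measurable. Since $P(\hat\theta)$ solves (\ref{rep}), the derivative $\phi_A'=H(P(\hat\theta))$ is positive and nondecreasing.

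\begin{lem}\label{class}
For all large $t$ in $O_2$, each class $A$ has $c\le\phi_A'\le\rho$. Moreover, for $a\in A$ and $0\le s\le\delta t$,
\begin{align}
\log z_A(t+s)&=\phi_A(\tau_A(s))+O(e^{-\beta t/2}),\label{cl1}\\
\int_t^{t+s}\frac{dT_a}{z_a}&=\int_0^{\tau_A(s)}e^{-\phi_A(\tau)}\,d\tau+O\Big(\frac{e^{-\beta t/2}}{z_a(t)}\Big).\label{cl2}
\end{align}
Finally, $\tau_A(\delta t)\to\infty$ as $t\to\infty$ in $O_2$.
\end{lem}

\begin{proof}
Let $j$ be the heaviest member of $A$ at time $t$. Its neighbors outside $A$ are outside $J$, so their weights are $o(z_j)$. On $\Omega_0$ this gives $\sum_{a\in A}R_{ja}z_a\ge c_0z_j/2$, whence $\phi_A'(0)\ge c_0/2d^2$.

Let $\theta(s)=(T_a(t+s)-T_a(t))_{a\in A}$. No other class is adjacent to $A$, so Lemma \ref{local}(ii) gives
\begin{equation}\label{indep}
\log z_a(t+s)=\log z_a(t)+N_a(\theta(s))+O(te^{-\beta t}),\qquad a\in A.
\end{equation}
Lemma \ref{local}(iii) then gives $\theta(s)=\int_0^sP(\theta)\,d\tau_A+O(t^2e^{-\beta t})$. The Lipschitz constant of $P$ depends only on $R$. By Gronwall's inequality, $|\theta(s)-\hat\theta(\tau_A(s))|\le Ct^2e^{-\beta t+C\delta t}$. Fixing $\delta$ small enough yields (\ref{cl1}).

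Since $1/z_a$ is monotone, Lemma \ref{local}(iii) and an integration by parts show that $\int dT_a/z_a$ and $\int dT_A/z_A$ differ by $O(te^{-\beta t}/z_a(t))$. Now (\ref{cl2}) follows from (\ref{cl1}) and the bound $\int_0^\infty e^{-\phi_A}\le C/z_A(t)$.

Lastly, choose $b\in A\cap\supp p$. In $O_1$ the coordinate $q_b$ is bounded below, so Proposition \ref{nash} shows that $N_b(q)\to h_\infty$ along times in $O_1$. Thus $\log z_b$ increases by $h_\infty\delta t+o(t)$ during $[t,t+\delta t]$. By (\ref{indep}) this increase is at most $\rho\tau_A(\delta t)+o(1)$.
\end{proof}

The next three claims say that, for as long as $q(t)$ is near $p$, the classes have comparable weights and the walk passes among them more and more often.

\medskip\noindent{\bf Claim 1.} \emph{There is a constant $K$ such that $\nu(t)\le Kz_B(t)$ for every class $B$ and all large $t$ in $O_3$.}

Let $\sigma_k$ be the first time after $k$ that is in $O_2$ and at which $z_X\ge K'z_B$ for some class $B$. Suppose that $\sigma_k$ is finite and $k$ is large. By Lemma \ref{class}, the walk goes on to spend two units of time in $B$, and meanwhile $z_B$ grows by a factor of at most $e^{2\rho+1}$. So it spends two units of time at states of weight at most $(e^{2\rho+1}/K')\,z_{X_{\sigma_k}}(\sigma_k)$. For large $K'$, Lemma \ref{descent} shows that the conditional probability of this and $\Omega_0$ is at most $1/2$. By Lemma \ref{levy}, $z_X<K'z_B$ at all large times in $O_2$.

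Now let $t$ be in $O_3$ and take $t'$ from (\ref{last}). Since $\nu(t')\ge\nu(t)/2d$, Proposition \ref{nash} gives $t'=t-o(t)$, so $t'$ is in $O_2$. Hence $\nu(t)\le2dK'z_B(t')\le2dK'z_B(t)$. \qed

\medskip\noindent{\bf Claim 2.} \emph{There is a constant $L$ such that, for all large $t$ in $O_4$, the walk spends at least one unit of time in every class during $[t,t+L]$.}

Some class $A$ has $\tau_A(L)\ge L/2d$. By (\ref{cl1}), $z_A$ grows by a factor of at least $\frac12e^{cL/2d}$. By Claim 1, every $z_B$ then grows by a factor of at least $\frac12K^{-2}e^{cL/2d}$. For large $L$, (\ref{cl1}) forces $\tau_B(L)\ge1$. \qed

\medskip\noindent{\bf Claim 3.} \emph{For $a,b\in J$, $\nu(t)r_{ab}(t)\to0$ as $t\to\infty$ in $O_5$.}

Fix $\ee>0$, and suppose that $\nu r_{ab}\ge\ee$ at a large time $t$ in $O_5$. Take $t'$ from (\ref{last}) and put $j=X_{t'}$. As before, $t'$ is in $O_4$. Resistances are nonincreasing, so $z_jr_{ab}\ge\ee/2d$ at time $t'$. By the triangle inequality and Lemma \ref{local}(i), the class $B$ of either $a$ or $b$ satisfies
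\begin{equation}\label{far}
z_jr_{jb'}\ge\ee/5d\quad\text{for all }b'\in B
\end{equation}
at time $t'$. Let $\sigma_k$ be the first time after $k$ that is in $O_4$ and at which (\ref{far}) holds for $j=X$ and some class $B$. It must be shown that some $\sigma_k$ is infinite.

Let $\psi(i)$ be the probability that the frozen chain hits $j$ before $B$. It is harmonic off $B\cup\{j\}$. The effective conductance from $j$ to $B$ is at most $\sum_{b'\in B}1/r_{jb'}$. So by (\ref{far}) and (\ref{lip}), $-\LL\psi(j)\le C'$ throughout $[\sigma_k,\sigma_k+L]$, for a constant $C'$ depending on $\ee$ and $L$. Therefore $e^{(C'+C_1)s}\psi(X_{\sigma_k+s})$, stopped on hitting $B$, is a submartingale for $s\le L$, and it starts at one. With conditional probability at least $e^{-(C'+C_1)L}$, the walk thus avoids $B$ for time $L$. By Claim 2 this happens for only finitely many $k$, and Lemma \ref{levy} finishes the argument. \qed

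\medskip
It remains to play the noise against the deterministic motion. Let $\eta\le\delta_0/6$, and let $t=\sigma_k$ be the first time after $k$ at which $|q-p|\le\eta$. Fix two classes $A$ and $B$, and let $a$ and $b$ be their heaviest members at time $t$. Put $\nu_0=\nu(t)$ and $\kappa=\nu_0r_{ab}(t)$. Apply Lemma \ref{anti} on $[t,t+\delta t]$ with
$$g=\frac{\nu_0}{\sqrt\kappa}\,g_{ab},\qquad f=\frac{\nu_0}{\sqrt\kappa}\Big(\frac{\one_a}{z_a}-\frac{\one_b}{z_b}\Big),\qquad y=\frac{\nu_0}{\sqrt\kappa}\int_0^\infty\big(e^{-\phi_A}-e^{-\phi_B}\big)\,d\tau.$$
Suppose that every $\sigma_k$ is finite. It will be shown that conditions (i)--(iii) of that lemma hold for all large $k$, with a nonrandom $M$. By Lemma \ref{levy}, the supposition then has probability zero on $\Omega_0$, which proves the proposition. Note that $z_a(t),z_b(t)\ge\nu_0/Kd$ by Claim 1, and that $\tau_A(s),\tau_B(s)\ge s/L-1$ by Claim 2.

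For (i), observe that $\nu(t+s)\ge c\nu_0e^{cs}$ by (\ref{cl1}). By Claim 3 and the monotonicity of resistance,
$$\nu_0r_{ab}(t+s)\le\min(\kappa,Ce^{-cs})\le C\kappa^{3/4}e^{-cs/4}.$$
With (\ref{lip}) this gives $\sup\|g\|+\int\|\dot g\|\le C\kappa^{1/4}$, which tends to zero by Claim 3.

For (ii), compute
$$(fg)_{t+s}=\frac{\nu_0}{z_a(t+s)}\,\frac{r_{ab}(t+s)}{r_{ab}(t)}\,\one_a\ge0.$$
By (\ref{cl2}), $\int fg\le\nu_0\int dT_a/z_a\le C$. Restricting to $s\le L$ and using (\ref{lip}),
$$\int fg\ge e^{-C_1L}\Big(\nu_0\int_0^1e^{-\phi_A}\,d\tau-o(1)\Big)\ge c.$$

For (iii), (\ref{cl2}) and the lower bounds on $\tau_A,\tau_B$ give $|\int f-y|\le\kappa^{-1/2}e^{-c't}$, where $c'>0$ does not depend on $\eta$. On the other hand, the edges that are not strong separate $a$ from $b$. By (\ref{trop}), each has conductance at most $Ce^{(H(p)+C\eta)t}$ at time $t$, while $\nu_0\ge ce^{(H(p)-C\eta)t}$. Hence $\kappa\ge ce^{-2C\eta t}$. Choosing $\eta$ with $C\eta<c'$ makes $\int f-y$ tend to zero. \qed

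\section{Proof of Theorem \ref{T2}}\label{stab}

The principle that noise prevents convergence to an unstable point is due to \cite{Pe1,BD}; see \cite{RT} for a recent account. A direct proof is given here, because the size of the noise depends on how well the support of the limit is connected.

Fix a Nash point $p$ that is not stable. Put $\Sigma=\supp p$, $\Gamma=\Gamma(\Sigma)$ and $h=H(p)$, noting that $|\Sigma|\ge2$. Let $\mathcal B$ be the event that $\Omega_0$ occurs and $v(t)$ converges to a point $p'$ with support $\Sigma$ and $|p'-p|<\ee$. By Lindel\"of's theorem, applied to each support in turn, it suffices to show that $\P(\mathcal B)=0$ for some $\ee>0$. Take $\ee<\frac12\min_{i\in\Sigma}p_i$. The constants below do not depend on $\ee$.

The operator $\mathcal A\phi(i)=\sum_jR_{ij}p_j\phi_j$ is self-adjoint on $L^2(p)$, and $\mathcal A\one=h\one$. Its quadratic form at $\phi$ is the value of $H$ at $(p_i\phi_i)_i$. As $p$ is not stable, $\mathcal A$ has a positive eigenvalue on the functions of mean zero. Let $\mathcal U$ be an orthonormal basis of eigenfunctions for the positive part of $\mathcal A$ on those functions. Extend each $\ell\in\mathcal U$, with eigenvalue $\lambda$, to all states by $\ell_i=\lambda^{-1}\sum_jR_{ij}p_j\ell_j$. Then
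\begin{equation}\label{left}
\ell^{\top}B=\lambda\ell^{\top},\qquad\text{where }B=(\diag p-pp^{\top})R.
\end{equation}

The variance of the noise will be measured by
$$\kappa(t)=\nu(t)\max_{a,b\in\Sigma}r_{ab}(t)\ge\frac1{\rho\,\nu(t)}.$$

\begin{lem}
Let $G_t$ be the event that for all $s\ge t$,
\begin{gather}
|v(s)-p|\le\ee,\qquad|\xi(s)-\xi(t)|\le\ee,\label{G1}\\
\kappa(t)\le\ee,\qquad\kappa(s)\le2d^3\kappa(t),\label{G2}\\
\sum_{k\notin\Gamma}\int_t^\infty(dT_k+v_k\,du)\le\ee\sqrt{\kappa(t)}.\label{G3}
\end{gather}
Almost surely on $\mathcal B$, the event $G_t$ occurs for all large $t$.
\end{lem}

\begin{proof}
Condition (\ref{G1}) follows from (\ref{xi}). For (\ref{G2}), note that $r_{ab}$ lies between $d^{-2}$ and $d$ times the minimum, over paths from $a$ to $b$, of the largest $1/c_{ij}$ on the path. The limit $p'$ has one class. So for $a,b\in\Sigma$ and large $t$, (\ref{trop}) shows that an optimal path uses only edges that are strong for $p'$. For such an edge, (\ref{zbar}) shows that $\log(\bar z_i\bar z_j/\sum_k\bar z_k)$ has derivative tending to $N_i(p')+N_j(p')-H(p')>0$. Thus $c_{ij}/\nu\to\infty$, and for large $t$ this ratio never falls below half its value at $t$. This proves (\ref{G2}).

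If $k\notin\Gamma$ then $N_k(p')=0$, so $z_k=e^{o(t)}$ and $\int_t^\infty v_k\le\nu(t)^{-1+o(1)}$. If $k$ is visited finitely often, $T_k$ is eventually constant. Otherwise, by Theorem \ref{T3}, $k$ has a neighbor $j\in J(p')$, and $z_j=\nu^{1-o(1)}$. The number of jumps from $k$ to $j$ up to time $t$ is at most $Z_k(t)+1=e^{o(t)}$, so its compensator $\int_0^tR_{kj}z_j\,dT_k$ is also at most $e^{o(t)}$. Hence $T_k(t+1)-T_k(t)\le\nu(t)^{-1+o(1)}$. Summing gives (\ref{G3}), since $\sqrt\kappa\ge c\nu^{-1/2}$.
\end{proof}

By Lemma \ref{levy}, it remains to show that $\P_t(G_t)\le1-c$ when $\ee$ is small. Condition on $\F_t$, restart the clock and the processes $T$ and $\xi$ from zero, and write $G=G_t$ and $\kappa=\kappa(0)$. There are three steps.

\medskip\noindent(A) \emph{The noise is at most of order $\sqrt\kappa$.}
Each $a\in\Gamma$ has a neighbor $a'\in\Sigma$, and $r_{aa'}\le C/(z_a\nu)$ on $G$. By the triangle inequality and (\ref{G2}), on $G$ at all times
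\begin{equation}\label{pairs}
z_az_br_{ab}/\nu\le C\kappa\qquad(a,b\in\Gamma).
\end{equation}
Apply Lemma \ref{avg} to these pairs at each time $k=0,1,\dots$, with $y=K(k+1)$. The terms $\xi_{ab}$ with $a$ or $b$ outside $\Gamma$ have total variation at most $\ee\sqrt\kappa$, by (\ref{G3}). So there is a $G'\subseteq G$ on which
\begin{equation}\label{noise}
|\xi(s)|\le CK(1+s)^2\sqrt\kappa\qquad(s\ge0),
\end{equation}
and $\P(G\setminus G')$ tends to zero as $K\to\infty$, uniformly in $\ee$ and in the starting state.

\medskip\noindent(B) \emph{For $\ell\in\mathcal U$, the values of $\Xi=\int_0^\infty e^{-\lambda s}\ell\cdot d\xi(s)$ on $G'$ lie in an interval of length $CK\ee\sqrt\kappa$.}
Take two paths in $G'$, mark the second with a tilde, and put $D=T-\tilde T$. Differentiating along the segment from $\tilde T$ to $T$ gives $v-\tilde v=B(s)D$. Here $B(s)$ is an average of matrices $(\diag w-ww^{\top})R$, with $w\in\triangle$ proportional to $(v_i^\theta\tilde v_i^{1-\theta})_i$ for $0\le\theta\le1$. So $B(s)=B+O(\ee)$, and
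$$D(s)=\int_0^sBD\,du+e(s),\qquad e(s)=\int_0^s(B(u)-B)D\,du+\xi(s)-\tilde\xi(s).$$

Choose $\mu>0$ smaller than every positive real part of an eigenvalue of $B$, and let $\|x\|_\mu=\sup_se^{-\mu s}|x(s)|$. Since $|D(s)|\le2s$, both $\|D\|_\mu$ and $\|e\|_\mu$ are finite. Let $\Pi_+$ be the spectral projection of $B$ for the eigenvalues with positive real part, and $\Pi_-$ its complement. The function $x=D-e$ solves $\dot x=Bx+Be$ with $x(0)=0$, and $\|x\|_\mu<\infty$. Therefore
$$x(s)=\int_0^se^{(s-u)B}\Pi_-Be(u)\,du-\int_s^\infty e^{(s-u)B}\Pi_+Be(u)\,du.$$
It follows that $\|D\|_\mu\le C\|e\|_\mu\le C\ee\|D\|_\mu+C\|\xi-\tilde\xi\|_\mu$. For small $\ee$, (\ref{noise}) now gives $\|D\|_\mu\le CK\sqrt\kappa$.

By (\ref{left}), $e^{-\lambda s}\ell\cdot de=d(e^{-\lambda s}\ell\cdot D)$, whose integral over $[0,\infty)$ is zero. Hence $|\Xi-\tilde\Xi|\le C\ee\|D\|_\mu\le CK\ee\sqrt\kappa$.

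\medskip\noindent(C) \emph{For some $\ell\in\mathcal U$, Lemma \ref{anti} applies to $\Xi/\sqrt\kappa$.}
Let
$$\EE_s(\phi)=-\sum_iv_i\phi_i\,\LL\phi(i)=\frac1{2\nu}\sum_{i,j}c_{ij}(\phi_i-\phi_j)^2$$
be the Dirichlet form at time $s$. First find $\ell\in\mathcal U$ and a function $\phi$, depending only on the starting state, such that
\begin{equation}\label{test}
\|\phi\|\le C,\qquad\EE_0(\phi)\le C/\kappa,\qquad|\langle\phi,\ell\rangle_p|\ge c.
\end{equation}
Let $C''$ be a large constant. If $\nu(0)\kappa\le C''$, take any $\ell\in\mathcal U$ and $\phi=\ell$; then $\EE_0(\phi)\le C\nu(0)\le CC''/\kappa$. Otherwise take $\phi=g_{ab}/r_{ab}$ at time zero, for a pair $a,b\in\Sigma$ of maximal resistance. Then $\EE_0(\phi)=1/\kappa$. Also $\phi(a)-\phi(b)=1$, so the variance of $\phi$ under $p$ is bounded below. Moreover
$$\langle\phi,(h-\mathcal A)\phi\rangle_p=\tfrac12\sum_{i,j}R_{ij}p_ip_j(\phi_i-\phi_j)^2\le\frac{4\EE_0(\phi)}{\nu(0)}\le\frac4{C''}.$$
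So the part of $\phi$ in the nonpositive eigenspaces of $\mathcal A$ has squared norm at most $4/(hC'')$. For large $C''$, half of the variance lies in the span of $\mathcal U$, which gives (\ref{test}).

With this $\ell$, define
$$\gamma=\sum_{a\ne b\in\Gamma}\ell_a\frac{z_az_b}\nu\,g_{ab},\qquad\varphi=-\LL\gamma=\sum_{a,b\in\Gamma}\ell_a(v_b\one_a-v_a\one_b).$$
On $G$, (\ref{pairs}) and (\ref{lip}) give $\|\gamma\|+\|\dot\gamma\|\le C\kappa$. Also $\|\varphi\|+\|\dot\varphi\|\le C$, and $\varphi=\ell+O(\ee)$ on $\Gamma$. Take $g_s=\kappa^{-1/2}e^{-\lambda s}\gamma_s$ on $[0,\infty)$. Then on $G$,
$$\sup\|g\|+\int\|\dot g\|\le C\sqrt\ee,\qquad\int|fg|\le C,\qquad\int f=\frac\Xi{\sqrt\kappa}+O(\ee),$$
the last by (\ref{G3}). Writing $dT=v\,ds+d\xi$ and integrating by parts, (\ref{G1}) gives
$$\int fg=\frac1\kappa\int_0^\infty e^{-2\lambda s}\EE_s(\gamma_s)\,ds+O(\ee).$$
For $s\le1$ we have $\EE_s(\phi)\le C/\kappa$. So by Cauchy--Schwarz and (\ref{test}),
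$$\EE_s(\gamma_s)\ge\frac{(\sum_iv_i\phi_i\varphi_i)^2}{\EE_s(\phi)}\ge c\kappa$$
when $\ee$ is small. Hence $\int fg\ge c$ on $G$.

\medskip
Condition (ii) of Lemma \ref{anti} thus holds on $G$ with an $M$ independent of $\ee$ and $K$. Let $c_*$ correspond to this $M$, and choose $K$ so that $\P(G\setminus G')\le c_*/2$. By (B) and (C), if $\ee$ is small enough then conditions (i) and (iii) hold on $G'$, with $y$ depending only on the starting state. So $\P(G)\le1-c_*/2$, and Theorem \ref{T2} is proved. \qed

\section{Examples and further questions}\label{ex}

\noindent Example 1: Let $R$ be the adjacency matrix of a finite graph without loops. By \cite[Theorem 2]{BT}, the support of a stable point is a complete $k$-partite subgraph for some $k\ge2$, and each part has mass $1/k$. So almost surely the walk settles on such a subgraph, spends a fraction $1/k$ of its time in each part, and has a limiting frequency at every vertex. By Corollary \ref{C4}, the same is true on trees of bounded degree, where the range is almost surely finite \cite{Vo}.

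\medskip\noindent Example 2: Suppose that the graph is connected. By \cite[Theorem 3]{BT}, the walk converges with positive probability to a point in any given neighborhood of a strictly stable point. So whenever all stable points are strictly stable, Theorem \ref{T2} identifies the support of the law of $V(\infty)$: it is the set of stable points. In general a stable point need not be a possible limit. For $R=\left[\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right]$ the point $(1,0)$ is stable, but $z_2/z_1$ is nondecreasing.

\medskip\noindent Example 3: Let
$$R=\begin{bmatrix}3&3&3\\3&2&1\\3&1&\alpha\end{bmatrix},\qquad\alpha\in\{3,4\}.$$
Then $V(\infty)=(1,0,0)$ with positive probability. To see this, note that $z_az_br_{ab}\le1$ and $\nu(t)\ge\nu(0)e^t$. Condition on a $W$ with $W_3/W_2<1/10$ and $\nu(0)$ large. By Lemma \ref{avg}, with positive probability $|\xi_i(t)|\le1/10$ for all $i$ and $t$. On that event
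$$\log\frac{z_3}{z_2}=\log\frac{W_3}{W_2}-T_2+(\alpha-1)T_3\le\log\frac1{10}+\frac4{10}+\int_0^t(3v_3-v_2)\,ds,$$
so $z_3/z_2$ never reaches $1/3$. Also $z_2/z_1=(W_2/W_1)e^{-T_2-2T_3}$. If $\int v_2$ were finite, then $T_2$ and $T_3$ would be bounded and $v_2$ would be bounded below, which is absurd. So $T_2\to\infty$ and $v\to(1,0,0)$.

When $\alpha=4$, $H(1-s,0,s)=3+s^2$, so ``stable'' cannot be replaced by ``a local maximum of $H$'' in Theorem \ref{T2}. When $\alpha=3$, the whole segment from $(1,0,0)$ to $(0,0,1)$ is critical. So the limit can have an atom in a nontrivial component of the critical set, and the nonatomicity anticipated in \cite[Section 6]{Pe2} does not hold without exception.

\medskip
Two matters are not settled here. The first is to decide which points that are stable, but not strictly so, can occur as limits. The almost sure results of \cite{Ta1,LV} exclude particular points of this kind, and do not follow from Theorem \ref{T2}. An affirmative answer to the following would reduce the problem to a deterministic one.

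\begin{ques}
On a connected finite graph, does $V(\infty)$ have the same null sets as the limit of the solution of (\ref{rep}) started from a uniform random point of $\triangle$?
\end{ques}

The second is whether the finiteness of the range in Corollary \ref{C4} is automatic. The constants in Lemma \ref{descent} depend on the number of states, so the present proof does not decide the following conjecture of Volkov \cite{Vo}.

\begin{ques}
If $R$ is the adjacency matrix of a graph of bounded degree and all initial weights are one, does the walk almost surely visit only finitely many vertices?
\end{ques}

\end{document}
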